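# Augmentation ideals, Grassmannian functor categories and the Krull filtration

Claude

*Autonomous unpublished manuscript*

*Abstract.* Let $\mathcal F$ be the category of functors between vector spaces over a finite field. We give an elementary proof of Djament's generalized simplicity theorem, using the commutative algebra structure of the standard projectives of $\mathcal F$. The proof rests on the Chinese remainder theorem and on Dedekind's argument for the independence of characters; no extension group is computed. It also shows that the embedding given by the theorem is an equivalence. We deduce the description of the Krull filtration of $\mathcal F$ known as the extremely strong artinian conjecture.

*Mathematics subject classification:* 18A25, 16P60, 18E35; secondary: 20C33.

*Keywords:* functor categories, Grassmannians, augmentation ideals, Krull filtration.

**Contents.** Introduction. Part I: Recollections (§§1–2). Part II: Preliminaries on the ideals of $P_V$ (§§3–6). Part III: Main results (§§7–8).

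## Introduction

Let $\Bbbk$ be a finite field and $\mathcal F$ the category of functors from finite-dimensional $\Bbbk$-vector spaces to $\Bbbk$-vector spaces. Putman, Sam and Snowden proved that $\mathcal F$ is locally noetherian ([PS17], [SS17]), but their theorem does not describe its Krull filtration $(\mathcal K_n(\mathcal F))$. To study this filtration, Djament introduced in [Dja06a] the category $\mathcal F_{\mathcal Gr,n}$ of functors on vector spaces equipped with an $n$-dimensional subspace, together with the functor
$$\omega_n:\mathcal F_{\mathcal Gr,n}\to\mathcal F,\qquad \omega_n(X)(V)=\bigoplus_{W\subset V,\ \dim W=n}X(V,W).$$

Over $\mathbb F_2$, Powell's endofunctors $\tilde\nabla_n$ ([Pow98b]) define localizing subcategories $\overline{\mathcal Nil}_{\tilde\nabla_n}$ of $\mathcal F$. Djament's *generalized simplicity theorem* ([Dja06b], Théorème 1 and §9) says that $\omega_n$ identifies the category $\mathcal F^{lf}_{\mathcal Gr,n}$ of locally finite objects with a localizing subcategory of $\overline{\mathcal Nil}_{\tilde\nabla_{n+1}}/\overline{\mathcal Nil}_{\tilde\nabla_n}$. It extends Powell's simplicity theorem [Pow98c]. We prove it in the following sharper form.

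**Theorem 1 (Generalized simplicity theorem).** *Suppose $\Bbbk=\mathbb F_2$ and let $n\ge0$. The functor $\omega_n$ sends $\mathcal F^{lf}_{\mathcal Gr,n}$ into $\overline{\mathcal Nil}_{\tilde\nabla_{n+1}}$ and induces an equivalence*
$$\mathcal F^{lf}_{\mathcal Gr,n}\xrightarrow{\ \simeq\ }\overline{\mathcal Nil}_{\tilde\nabla_{n+1}}/\overline{\mathcal Nil}_{\tilde\nabla_n}.$$
*In particular, if $X$ is simple, then $\omega_n(X)$ is simple in $\mathcal F/\overline{\mathcal Nil}_{\tilde\nabla_n}$.*

The only earlier proof of Djament's theorem known to us is his own. It uses the main cohomological theorem of [Dja06a], a second vanishing theorem for $\tilde\nabla_n$-nilpotent functors, the classification of simple Grassmannian functors and Powell's tensor product theorem [Pow01]. It then combines estimates of $\tilde\nabla_n\omega_n$ with an induction on polynomial degree. None of these is used here. Our only outside input is the formalism of quotient categories.

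The starting point is that the standard projective $P_V=\Bbbk[\hom(V,-)]$ takes its values in commutative algebras. Each subspace $W$ of $V$ gives an ideal $\mathfrak p_W=\ker(P_V\to P_W)$, and
$$\mathfrak p_W+\mathfrak p_{W'}=\mathfrak p_{W\cap W'}.$$
Let $\mathcal S_n$ consist of the functors in which every element is killed by a product of ideals $\mathfrak p_W$ with $\dim W\le n$. Dedekind's argument shows that $\mathcal S_n=\overline{\mathcal Nil}_{\tilde\nabla_{n+1}}$ over $\mathbb F_2$. Modulo $\mathcal S_{n-1}$, the ideals attached to distinct $n$-dimensional subspaces behave like comaximal ideals. The Chinese remainder theorem therefore splits the generators of $\mathcal S_n$ into sums indexed by a Grassmannian, and these sums lie in the image of $\omega_n$. The theorem follows from this by a formal argument.

Only the comparison with $\tilde\nabla_n$ requires $\Bbbk=\mathbb F_2$. One further lemma gives the following result.

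**Theorem 2.** *For every finite field $\Bbbk$ and every $n\ge0$, one has $\mathcal K_n(\mathcal F)=\mathcal S_n$, and $\omega_n$ induces an equivalence $\mathcal F^{lf}_{\mathcal Gr,n}\simeq\mathcal K_n(\mathcal F)/\mathcal K_{n-1}(\mathcal F)$.*

This is the extremely strong artinian conjecture, in the form stated in the introduction of [Dja06a] (see also [Dja07], §12.2). It is reported as open in [DT24].

**Corollary 3.** *If $F$ is a nonzero functor of finite length and $\dim V=n$, then $P_V\otimes F$ belongs to $\mathcal K_n(\mathcal F)$ and not to $\mathcal K_{n-1}(\mathcal F)$.*

Over $\mathbb F_2$, the structure of these functors was determined for $n\le3$ by Powell and Djament ([Pow98a], [Pow00], [Dja06b], [Dja09]). The Krull dimension of the standard projectives in general is listed as an open problem in [Gan26].

Several ideas below are borrowed. Describing polynomial maps by powers of an augmentation ideal is classical ([Pas79]), and the definition of $\mathcal S_n$ imitates the description of exponential polynomials by products of maximal ideals in a group algebra. Our use of ideals was suggested by the rank stratification of Sam and Snowden for equivariant modules in characteristic zero ([SS19]). The facts on finite objects reproved in §6 are essentially due to Kuhn [Kuh94] for $n=0$ and to Djament [Dja06a] in general. Comparing a subfunctor of $\omega_n(X)$ with the subfunctor generated by its components is also Djament's strategy. The graph argument in §7 is standard.

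### Notation and conventions

1. The letters $U,V$ denote finite-dimensional $\Bbbk$-vector spaces, and $E_n=\Bbbk^n$. We write $\mathcal Gr_n(V)$ for the set of $n$-dimensional subspaces of $V$, and $W^\perp\subset V^*$ for the annihilator of $W$. For $l\in V^*$ and $u\in U$, the map $v\mapsto l(v)u$ is written $l\otimes u$. The standard basis of $\Bbbk^r$ is $(\epsilon_i)$.
2. An object is *finite* if it has finite length, and *locally finite* if it is the sum of its finite subobjects. A full subcategory is *localizing* if it is closed under subobjects, quotients, extensions and direct sums.
3. Let $\mathcal C$ be a localizing subcategory of $\mathcal F$ and $T:\mathcal F\to\mathcal F/\mathcal C$ the quotient functor. We use the following facts ([Gab62], Chapter III).
   - The functor $T$ is exact and commutes with direct sums. One has $TF=0$ if and only if $F\in\mathcal C$.
   - Every subobject of $TF$ comes from a subfunctor of $F$.
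   - Every morphism $TF\to TG$ is represented by a morphism $F'\to G/G'$, where $F/F'$ and $G'$ are in $\mathcal C$.
   - If $\mathcal D\supset\mathcal C$ is localizing, then $\mathcal D/\mathcal C$ is a localizing subcategory of $\mathcal F/\mathcal C$.
4. One sets $\mathcal K_{-1}(\mathcal F)=0$. For $n\ge0$, $\mathcal K_n(\mathcal F)$ is the preimage in $\mathcal F$ of the localizing subcategory of $\mathcal F/\mathcal K_{n-1}(\mathcal F)$ generated by the simple objects.

# Part I. Recollections

## 1. The projectives $P_V$ and the functors $\tilde\nabla_n$

The space $P_V(U)=\Bbbk[\hom(V,U)]$ is the group algebra of the additive group $\hom(V,U)$. Thus $[f][g]=[f+g]$ and $1=[0]$. The maps $g_*:P_V(U)\to P_V(U')$ and $f^*:P_{V'}(U)\to P_V(U)$ induced by $g:U\to U'$ and $f:V\to V'$ are algebra homomorphisms.

**Notation 1.1.** For $x\in F(V)$, let $\hat x:P_V\to F$ be the morphism $[f]\mapsto F(f)x$. Its image is the subfunctor $\langle x\rangle$ generated by $x$. A subfunctor $\mathfrak a$ of $P_V$ *kills* $x$ if $\hat x(\mathfrak a)=0$.

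If $y=F(f)x$, then $\hat y=\hat x\circ f^*$. No module structure on $F$ is involved here, and $\ker\hat x$ need not be an ideal.

**Definition 1.2.** Suppose $\Bbbk=\mathbb F_2$ and $n\ge1$. For $F\in\mathcal F$, set
$$\tilde\nabla_nF(U)=\operatorname{im}\Big(\sum_{l\in E_n^*}F(1_U\oplus l):F(U\oplus E_n)\to F(U\oplus\Bbbk)\Big).$$
The category $\overline{\mathcal Nil}_{\tilde\nabla_n}$ is the localizing subcategory generated by the functors annihilated by some power of $\tilde\nabla_n$. By convention, $\overline{\mathcal Nil}_{\tilde\nabla_0}=0$.

The functor $\tilde\nabla_n$ preserves inclusions. By induction on $r$,
$$\tilde\nabla_n^{\,r}F(U)=\operatorname{im}\Big(\sum_{l_1,\dots,l_r\in E_n^*}F(1_U\oplus l_1\oplus\dots\oplus l_r):F(U\oplus E_n^{\,r})\to F(U\oplus\Bbbk^r)\Big).\tag{1}$$

*Remark 1.3.* In [Dja06b], $\tilde\nabla_nF$ is defined by division functors, as the kernel of $(F:I)\to(F:p_{n-1}I)$. The two definitions agree. Indeed, $p_{n-1}I$ is the functor of functions of degree $<n$ on the dual space, which is the kernel of the $n$-th deviation $I\to I_{E_n}$ induced by $\sum_l[l]$. The functor $(F:-)$ turns kernels into cokernels, and $(F:I_V)=F(-\oplus V)$.

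## 2. The category $\mathcal F_{\mathcal Gr,n}$ and the functor $\omega_n$

**Definition 2.1.** Consider the category of pairs $(V,W)$ with $W\in\mathcal Gr_n(V)$, where a morphism $(V,W)\to(V',W')$ is a linear map $f:V\to V'$ with $f(W)=W'$. The functors from this category to vector spaces form $\mathcal F_{\mathcal Gr,n}$. For such a functor $X$, set
$$\omega_n(X)(V)=\bigoplus_{W\in\mathcal Gr_n(V)}X(V,W).$$
A linear map $f:V\to V'$ acts on the summand $X(V,W)$ by $X(f):X(V,W)\to X(V',f(W))$ if $f|_W$ is injective, and by zero otherwise.

The functor $\omega_n$ is exact and commutes with direct sums. We regard elements of $X(V,W)$ as elements of $\omega_n(X)(V)$, so that Notation 1.1 applies to them. We say that $X$ *vanishes in dimension $\le m$* if $X(U,B)=0$ whenever $\dim U\le m$.

# Part II. Preliminaries on the ideals of $P_V$

## 3. The subcategories $\mathcal S_n$

An *ideal* of $P_V$ is a subfunctor $\mathfrak a$ such that each $\mathfrak a(U)$ is an ideal of $P_V(U)$. Sums, products and intersections of ideals, formed value by value, are again ideals.

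For a subspace $W$ of $V$, let $\mathfrak p_W$ be the kernel of the restriction $P_V\to P_W$. The group $\hom(W,U)$ is the quotient of $\hom(V,U)$ by $W^\perp\otimes U$. Hence the ideal $\mathfrak p_W(U)$ is generated by the elements $[g]-1$ with $g|_W=0$, and already by the elements $[l\otimes u]-1$ with $l\in W^\perp$ and $u\in U$. Note that $\mathfrak p_V=0$.

**Lemma 3.1.**

1. *If $f:V\to V'$ is linear and $f(W)\subset W'$, then $f^*\mathfrak p_{W'}\subset\mathfrak p_W$.*
2. *For finite families $(A_i)$ and $(B_j)$ of subspaces of $V$,*
$$\prod_{i,j}\mathfrak p_{A_i\cap B_j}\subset\prod_i\mathfrak p_{A_i}+\prod_j\mathfrak p_{B_j}.$$

*Proof.* The first assertion is clear on generators. The equality $(A\cap B)^\perp=A^\perp+B^\perp$ gives $\mathfrak p_{A\cap B}=\mathfrak p_A+\mathfrak p_B$. The second assertion follows by applying twice the inclusion $\prod_j(\mathfrak a+\mathfrak b_j)\subset\mathfrak a+\prod_j\mathfrak b_j$, which holds in any commutative ring. ∎

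**Definition 3.2.** Let $n\ge-1$. An *$n$-product* in $P_V$ is an ideal $\mathfrak p_{W_1}\cdots\mathfrak p_{W_r}$ with $\dim W_i\le n$ for all $i$. Repetitions are allowed, and the empty product is $P_V$. An element of a functor is *$n$-small* if some $n$-product kills it. We denote by $\mathcal S_n$ the full subcategory of functors all of whose elements are $n$-small.

Thus $\mathcal S_{-1}=0$, and every element of $F(V)$ is $(\dim V)$-small.

**Proposition 3.3.** *The $n$-small elements of a functor form a subfunctor. The subcategory $\mathcal S_n$ is localizing.*

*Proof.* If ideals $\mathfrak a$ and $\mathfrak a'$ kill $x$ and $x'$ respectively, then $\mathfrak a\mathfrak a'$ kills their linear combinations. If $\prod\mathfrak p_{W_i}$ kills $x$, then $\prod\mathfrak p_{f(W_i)}$ kills $F(f)x$, by Lemma 3.1(1). This proves the first assertion and closure under direct sums. Closure under subobjects and quotients is clear.

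Suppose that $F'\subset F$ and $F/F'$ are in $\mathcal S_n$, and let $x\in F(V)$. Choose an $n$-product $\mathfrak a=\mathfrak p_{W_1}\cdots\mathfrak p_{W_r}$ with $\hat x(\mathfrak a)\subset F'$. Put $V'=V\oplus V/W_1\oplus\dots\oplus V/W_r$. Let $j_0,\dots,j_r:V\to V'$ be the canonical maps onto the summands, and $\pi:V'\to V$ the first projection. The element
$$y=\hat x\Big([j_0]\prod_{i=1}^r([j_i]-1)\Big)$$
lies in $F'(V')$, so it is killed by an $n$-product $\prod_k\mathfrak p_{B_k}$. Set $\mathfrak b=\prod_k\mathfrak p_{\pi(B_k)}$, an $n$-product in $P_V$.

Given maps $g_i:V\to U$ vanishing on $W_i$, define $h:V'\to U$ by $hj_0=0$ and $hj_i=g_i$. For every $b\in P_V(U)$,
$$\hat x\Big(b\prod_{i=1}^r([g_i]-1)\Big)=\hat y\big(\pi^*(b)\,[h]\big),$$
since for $b=[g]$ both sides equal $F(g\pi+h)y$. The right side vanishes for $b\in\mathfrak b(U)$, by Lemma 3.1(1). Hence $\mathfrak a\mathfrak b$ kills $x$. ∎

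## 4. Comparison with $\tilde\nabla_n$-nilpotence

**Convention.** In this section, $\Bbbk=\mathbb F_2$ and $n\ge1$.

For $h:V\to E_n$ and $u\in U$, put
$$\theta(h,u)=\sum_{l\in E_n^*}[lh\otimes u]\in P_V(U).$$
Since $g_*\theta(h,u)=\theta(h,gu)$, these elements generate an ideal $\mathfrak t$ of $P_V$.

**Lemma 4.1.** *For $x\in F(V)$, one has $\tilde\nabla_n^{\,r}\langle x\rangle=0$ if and only if $\mathfrak t^r$ kills $x$.*

*Proof.* The space $\langle x\rangle(U\oplus E_n^{\,r})$ is spanned by the images of $x$ under the linear maps $(g,h_1,\dots,h_r):V\to U\oplus E_n^{\,r}$. By (1), the space $\tilde\nabla_n^{\,r}\langle x\rangle(U)$ is therefore spanned by the elements
$$\hat x\big([g]\,\theta(h_1,\epsilon_1)\cdots\theta(h_r,\epsilon_r)\big)\in F(U\oplus\Bbbk^r).$$
They vanish if $\mathfrak t^r$ kills $x$. Conversely, suppose they vanish. Apply the map $U\oplus\Bbbk^r\to U$ that is the identity on $U$ and sends each $\epsilon_i$ to an arbitrary $u_i$. Then $\hat x$ vanishes on all the elements $[g]\prod_i\theta(h_i,u_i)$, and these span $\mathfrak t^r(U)$. ∎

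**Lemma 4.2.**

1. *If $\dim W<n$, then $\mathfrak t\subset\mathfrak p_W$.*
2. *The ideal $\mathfrak t$ contains an $(n-1)$-product.*

*Proof.* If $\dim W<n$, the linear map $l\mapsto lh|_W$ has a nonzero kernel. Every term in the restriction of $\theta(h,u)$ to $W$ then occurs an even number of times. This proves (1).

For (2), we show by induction on $\dim W$ that $\mathfrak t+\mathfrak p_W$ contains an $(n-1)$-product. The case $W=V$ is the assertion. There is nothing to prove if $\dim W<n$. Otherwise, choose $h:V\to E_n$ with $h(W)=E_n$.

Fix $U$ and let $A=P_V(U)/\mathfrak t(U)$. The maps $\chi_l:u\mapsto[lh\otimes u]$ are characters $U\to A^\times$, with $\chi_0=1$ and $\sum_l\chi_l=0$. Choose $u_l\in U$ for each $l\neq0$, and consider the $A$-linear operators
$$(D_l\varphi)(u)=\chi_l(u_l)\varphi(u)-\varphi(u+u_l)$$
on functions $\varphi:U\to A$. They satisfy $D_l\chi_m=(\chi_l(u_l)-\chi_m(u_l))\chi_m$. Their composite therefore annihilates every $\chi_m$ with $m\ne0$. Applying it to $\sum_m\chi_m=0$ gives
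$$\prod_{l\ne0}(\chi_l(u_l)-1)=0.$$
As $U$ and the $u_l$ are arbitrary, this says that $\prod_{l\neq0}\mathfrak p_{\ker lh}\subset\mathfrak t$. By Lemma 3.1(2),
$$\prod_{l\ne0}\big(\mathfrak t+\mathfrak p_{W\cap\ker lh}\big)\subset\mathfrak t+\prod_{l\ne0}\mathfrak p_{W\cap\ker lh}\subset\mathfrak t+\mathfrak p_W.$$
Each $W\cap\ker lh$ is a proper subspace of $W$, so each factor on the left contains an $(n-1)$-product by induction. ∎

**Proposition 4.3.** *One has $\overline{\mathcal Nil}_{\tilde\nabla_n}=\mathcal S_{n-1}$.*

*Proof.* By Lemma 4.2, an element $x$ is $(n-1)$-small if and only if a power of $\mathfrak t$ kills it. By Lemma 4.1, this means that $\langle x\rangle$ is $\tilde\nabla_n$-nilpotent. So the localizing subcategory $\mathcal S_{n-1}$ contains all $\tilde\nabla_n$-nilpotent functors, and each of its objects is a sum of such functors. ∎

The equality also holds for $n=0$, where both sides are zero.

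## 5. The Chinese remainder theorem modulo $\mathcal S_{n-1}$

**Convention.** From now on, $\Bbbk$ is any finite field and $n\ge0$.

**Lemma 5.1.** *Let $\mathfrak s$ be an $m$-product in $P_V$, where $m\ge-1$, and let $\mathfrak c$ be any ideal of $P_V$. Then $\mathfrak c/\mathfrak s\mathfrak c\in\mathcal S_m$.*

*Proof.* Write $\mathfrak s=\prod_i\mathfrak p_{B_i}$ with $\dim B_i\le m$, and let $c=\sum_fc_f[f]\in\mathfrak c(V')$. For $f:V\to V'$, let $\gamma_f=(1,f):V\to V\oplus V'$ be its graph map. With $j:V'\to V\oplus V'$ the inclusion, put
$$z=\sum_fc_f[\gamma_f]=[\gamma_0]\,j_*(c)\in\mathfrak c(V\oplus V').$$
The projection onto $V'$ sends $z$ to $c$. It is thus enough to show that the class $\bar z$ of $z$ in $\mathfrak c/\mathfrak s\mathfrak c$ is $m$-small. We find two ideals that kill it.

First, $\hat z=\sum_fc_f\gamma_f^*$, and $\gamma_f^*$ vanishes on $\mathfrak p_{\gamma_f(V)}$. So $\prod_f\mathfrak p_{\gamma_f(V)}$ kills $z$.

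Second, identify $P_{V\oplus V'}$ with $P_V\otimes P_{V'}$. Then $\hat z(a\otimes a')=a\,\hat c(a')$, and $\hat c$ takes its values in $\mathfrak c$. So $\mathfrak s\otimes P_{V'}=\prod_i\mathfrak p_{B_i\oplus V'}$ kills $\bar z$.

Since $\gamma_f(V)\cap(B_i\oplus V')=\gamma_f(B_i)$, Lemma 3.1(2) shows that the $m$-product $\prod_{f,i}\mathfrak p_{\gamma_f(B_i)}$ kills $\bar z$. ∎

**Proposition 5.2.** *Let $W_1,\dots,W_N$ be distinct elements of $\mathcal Gr_n(V)$ and let $d\ge1$. The kernel and cokernel of the canonical morphism*
$$P_V\Big/\prod_i\mathfrak p_{W_i}^d\longrightarrow\bigoplus_iP_V/\mathfrak p_{W_i}^d$$
*belong to $\mathcal S_{n-1}$.*

*Proof.* The case $N\le1$ is trivial. For $N\ge2$, put $\mathfrak a=\prod_{i<N}\mathfrak p_{W_i}^d$ and $\mathfrak b=\mathfrak p_{W_N}^d$. There is an exact sequence
$$0\to(\mathfrak a\cap\mathfrak b)/\mathfrak a\mathfrak b\to P_V/\mathfrak a\mathfrak b\to P_V/\mathfrak a\oplus P_V/\mathfrak b\to P_V/(\mathfrak a+\mathfrak b)\to0.$$
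Since $\dim(W_i\cap W_N)<n$ for $i<N$, Lemma 3.1(2) shows that $\mathfrak a+\mathfrak b$ contains an $(n-1)$-product $\mathfrak s$. In particular $\mathfrak s(\mathfrak a\cap\mathfrak b)\subset\mathfrak a\mathfrak b$. The two outer terms are therefore quotients of $\mathfrak c/\mathfrak s\mathfrak c$, for $\mathfrak c=\mathfrak a\cap\mathfrak b$ and $\mathfrak c=P_V$ respectively. They belong to $\mathcal S_{n-1}$ by Lemma 5.1, and we conclude by induction on $N$. ∎

## 6. The functors $P_V/\mathfrak p_W^d$ and the image of $\omega_n$

Fix $W\in\mathcal Gr_n(V)$ and $d\ge1$. Grade the vector space $P_V(U)$ by the subspaces of $U$, giving $[f]$ the grade $f(W)$. The subspace $\mathfrak p_W^d(U)$ is spanned by the elements $[f]\prod_{i=1}^d([g_i]-1)$ with $g_i|_W=0$. Every map in the expansion of such an element agrees with $f$ on $W$. Hence **$\mathfrak p_W^d(U)$ is a graded subspace.**

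**Notation 6.1.** For $B\in\mathcal Gr_n(U)$, let $L^d_{V,W}(U,B)$ be the part of grade $B$ of $(P_V/\mathfrak p_W^d)(U)$. This defines an object $L^d_{V,W}$ of $\mathcal F_{\mathcal Gr,n}$. The parts whose grade has dimension $<n$ form a subfunctor of $P_V/\mathfrak p_W^d$. Dividing by it gives an epimorphism
$$\rho_W:P_V/\mathfrak p_W^d\twoheadrightarrow\omega_n(L^d_{V,W}).$$

**Lemma 6.2.**

1. *The kernel of $\rho_W$ belongs to $\mathcal S_{n-1}$.*
2. *Let $X\in\mathcal F_{\mathcal Gr,n}$. If $\mathfrak p_W^d$ kills $x\in X(V,W)$, then the morphism $P_V/\mathfrak p_W^d\to\omega_n(X)$ induced by $\hat x$ equals $\omega_n(\xi)\rho_W$ for some $\xi:L^d_{V,W}\to X$.*
3. *The object $L^d_{V,W}$ is finite.*

*Proof.* By Lemma 3.1(1), an element of grade $B$ of $P_V/\mathfrak p_W^d$ is killed by $\mathfrak p_B^d$. This gives (1). For (2), observe that $\hat x$ sends the part of grade $B$ into $X(U,B)$ if $\dim B=n$, and to zero otherwise.

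For (3), let $Z$ be a subquotient of $L^d_{V,W}$ and let $z\in Z(U,B)$. As just noted, $\mathfrak p_B^d$ kills $z$. Suppose $\dim U=n+r$ with $r\ge d$. Write $U$ as the direct sum of $B$ and $r$ lines, with projectors $e_0,e_1,\dots,e_r$. Then $\hat z$ vanishes on
$$[e_0]\prod_{i=1}^r([e_i]-1)=\sum_{S\subset\{1,\dots,r\}}(-1)^{r-|S|}[e_S],\qquad e_S=e_0+\sum_{i\in S}e_i.$$
For $S=\{1,\dots,r\}$, the map $e_S$ is the identity. Every other $e_S$ factors through the pair $(e_S(U),B)$, whose ambient space has smaller dimension. By induction on $\dim U$, if $Z$ vanishes in dimension $\le n+d-1$, then $Z=0$.

The length of $L^d_{V,W}$ is therefore at most $\sum_{r<d}\dim L^d_{V,W}(E_n\oplus\Bbbk^r,E_n)$, which is finite. ∎

**Proposition 6.3.** *For $X\in\mathcal F_{\mathcal Gr,n}$, consider the following conditions.*

- (a) *$X$ is locally finite.*
- (b) *For every pair $(V,W)$, each element of $X(V,W)$ is killed by a power of $\mathfrak p_W$.*
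- (c) *For some $m$, no nonzero subobject of $X$ vanishes in dimension $\le m$.*

*Then (a) and (b) are equivalent, and (c) implies both. In particular, $\omega_n$ sends $\mathcal F^{lf}_{\mathcal Gr,n}$ into $\mathcal S_n$.*

*Proof.* Assume (c) and let $x\in X(V,W)$. In characteristic $p$, the augmentation ideal of a finite $p$-group is nilpotent. So there is $d$ with $\mathfrak p_W^d(U)=0$ whenever $\dim U\le m$. Since $\mathfrak p_W^d$ is graded, $\hat x(\mathfrak p_W^d)=\omega_n(Y)$ for a subobject $Y$ of $X$. This subobject vanishes in dimension $\le m$, so it is zero. Thus (c) implies (b).

A finite object satisfies (c): take $m$ so large that none of its composition factors vanishes in dimension $\le m$. Hence (a) implies (b). The converse follows from Lemma 6.2(2) and (3). ∎

**Lemma 6.4.** *For every $X\in\mathcal F_{\mathcal Gr,n}$, the only $(n-1)$-small elements of $\omega_n(X)$ are zero.*

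*Proof.* Suppose that $x=(x_W)\in\omega_n(X)(V)$ is killed by $\mathfrak p_{B_1}\cdots\mathfrak p_{B_r}$, with $\dim B_i<n$. Fix $W\in\mathcal Gr_n(V)$ and choose $l_i\in B_i^\perp$ with $l_i|_W\ne0$. Let $j:V\to V\oplus\Bbbk^r$ be the inclusion, and put $j_S=j+\sum_{i\in S}l_i\otimes\epsilon_i$ for $S\subset\{1,\dots,r\}$. Then
$$0=\hat x\Big([j]\prod_i(1-[l_i\otimes\epsilon_i])\Big)=\sum_S(-1)^{|S|}\,\omega_n(X)(j_S)\,x.$$
If $j_S(W')=j(W)$, projecting to $V$ gives $W'=W$, and projecting to $\Bbbk^r$ then gives $S=\varnothing$. The component of index $j(W)$ of the equation is therefore $X(j)x_W=0$. As a morphism of pairs, $j$ has a retraction. So $x_W=0$. ∎

# Part III. Main results

## 7. The generalized simplicity theorem

Let $T:\mathcal F\to\mathcal F/\mathcal S_{n-1}$ be the quotient functor. For a space $V$ and $d\ge1$, set
$$\mathfrak q_V=\prod_{W\in\mathcal Gr_n(V)}\mathfrak p_W,\qquad L_V^d=\bigoplus_{W\in\mathcal Gr_n(V)}L^d_{V,W}.$$
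The object $L^d_V$ is finite. The morphisms $\rho_W$ define a morphism $\rho:P_V/\mathfrak q_V^d\to\omega_n(L_V^d)$. By Proposition 5.2 and Lemma 6.2(1), it induces an isomorphism
$$T\rho:T(P_V/\mathfrak q_V^d)\xrightarrow{\ \simeq\ }T\omega_n(L_V^d).\tag{2}$$

**Theorem 7.1.** *The functor $\bar\omega_n=T\omega_n:\mathcal F^{lf}_{\mathcal Gr,n}\to\mathcal S_n/\mathcal S_{n-1}$ is an equivalence.*

*Proof.* By Proposition 6.3, the functor is well defined, and its source is closed under subobjects, quotients and direct sums in $\mathcal F_{\mathcal Gr,n}$. It is exact and commutes with direct sums. By Lemma 6.4, it sends nonzero objects to nonzero objects. Hence it is faithful and reflects isomorphisms.

*Step 1: every subobject of $\bar\omega_n(X)$ is $\bar\omega_n(Y)$ for some $Y\subset X$.* Let $F$ be a subfunctor of $\omega_n(X)$ and let $x=(x_W)\in F(V)$. Choose $d\ge1$ such that $\mathfrak p_W^d$ kills $x_W$ for every $W$. Lemma 6.2(2) gives $\xi:L_V^d\to X$ such that $\omega_n(\xi)\rho$ is induced by $\hat x$. Let $Y_x$ be the image of $\xi$. Then $\langle x\rangle\subset\omega_n(Y_x)$, and $\omega_n(Y_x)/\langle x\rangle$ is a quotient of $\operatorname{coker}\rho$. It lies in $\mathcal S_{n-1}$ by (2).

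Put $Y=\sum_xY_x$, where $x$ runs over all elements of $F$. Then $F\subset\omega_n(Y)$, and $\omega_n(Y)/F$ is a quotient of $\bigoplus_x\omega_n(Y_x)/\langle x\rangle$. Thus $TF=\bar\omega_n(Y)$.

*Step 2: $\bar\omega_n$ is full.* Let $\varphi:\bar\omega_n(X)\to\bar\omega_n(X')$. By Step 1, its graph is $\bar\omega_n(Y)$ for some $Y\subset X\oplus X'$. Let $\pi:Y\to X$ and $\pi':Y\to X'$ be the projections. Since $\bar\omega_n(\pi)$ is invertible, so is $\pi$, and $\varphi=\bar\omega_n(\pi'\pi^{-1})$.

*Step 3: $\bar\omega_n$ is essentially surjective.* Let $F\in\mathcal S_n$. Every space is a retract of a larger one, so $F$ is generated by its elements $x\in F(V)$ with $\dim V\ge n$. For such $V$, every $\mathfrak p_B$ with $\dim B\le n$ contains $\mathfrak q_V$, because $B$ lies in an $n$-dimensional subspace. Hence some $\mathfrak q_V^d$ kills $x$. By (2), $T\langle x\rangle$ is a quotient of $\bar\omega_n(L_V^d)$.

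Summing over $x$ gives an epimorphism $\bar\omega_n(X)\to TF$ with $X$ locally finite. Its kernel is $\bar\omega_n(Y)$ for some $Y\subset X$, by Step 1. Therefore $TF\simeq\bar\omega_n(X/Y)$. ∎

*Proof of Theorem 1.* By Proposition 4.3, $\mathcal S_n=\overline{\mathcal Nil}_{\tilde\nabla_{n+1}}$ and $\mathcal S_{n-1}=\overline{\mathcal Nil}_{\tilde\nabla_n}$. So Theorem 7.1 gives the equivalence. The assertion on simple objects follows because $\mathcal S_n/\mathcal S_{n-1}$ is closed under subobjects in $\mathcal F/\mathcal S_{n-1}$. ∎

*Remark 7.2.* Suppose that $\Bbbk=\mathbb F_2$, $n\ge1$ and $X$ is simple. Then $\omega_n(X)$ is generated by one element. By Step 1, its quotient by any nonzero subfunctor lies in $\mathcal S_{n-1}$. The proof of Proposition 4.3 shows that this quotient is annihilated by a power of $\tilde\nabla_n$. When $X(V,W)$ depends only on $W$, this recovers Powell's simplicity theorem.

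## 8. The Krull filtration of $\mathcal F$

This section is not needed for Theorem 1. To identify $\mathcal S_n$ with $\mathcal K_n(\mathcal F)$, we must check that $\mathcal F/\mathcal S_{n-1}$ has no simple objects other than those already found.

**Lemma 8.1.** *Let $m\ge n$, let $X\in\mathcal F_{\mathcal Gr,m}$, and let $y\in\omega_m(X)(V_0)$ be nonzero. There are $Z\in\mathcal F^{lf}_{\mathcal Gr,n}$ and a morphism $\omega_m(X)\to\omega_n(Z)$ that does not vanish on $y$.*

*Proof.* Define $X'\in\mathcal F_{\mathcal Gr,n}$ by
$$X'(V,B)=\bigoplus_{W\in\mathcal Gr_m(V),\ W\supset B}X(V,W)\ \subset\ \omega_m(X)(V),$$
a morphism $f$ acting by $\omega_m(X)(f)$. Send $x\in X(V,W)$ to the sum of its copies in the spaces $X'(V,B)$, for $B\in\mathcal Gr_n(W)$. This defines injections $\delta_V:\omega_m(X)(V)\to\omega_n(X')(V)$.

These injections are natural in $V$. Indeed, if $f$ is injective on $W$, it maps $\mathcal Gr_n(W)$ bijectively onto $\mathcal Gr_n(f(W))$. Otherwise, $f$ sends both $x$ and $\delta_V(x)$ to zero.

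Let $Z$ be the quotient of $X'$ by its largest subobject that vanishes in dimension $\le\dim V_0$. Then $Z$ satisfies condition (c) of Proposition 6.3, so it is locally finite. Since $\omega_n(Z)(V_0)=\omega_n(X')(V_0)$, the image of $y$ in $\omega_n(Z)$ is nonzero. ∎

*Proof of Theorem 2.* By Theorem 7.1, it suffices to prove $\mathcal K_n(\mathcal F)=\mathcal S_n$. We argue by induction from $n=-1$, where both sides are zero. Assume $\mathcal K_{n-1}(\mathcal F)=\mathcal S_{n-1}$. By Theorem 7.1, the localizing subcategory $\mathcal S_n/\mathcal S_{n-1}$ of $\mathcal F/\mathcal S_{n-1}$ consists of locally finite objects. Hence $\mathcal S_n\subset\mathcal K_n(\mathcal F)$.

For the reverse inclusion, we show that every simple object $S$ of $\mathcal F/\mathcal S_{n-1}$ lies in $\mathcal S_n/\mathcal S_{n-1}$. In a functor representing $S$, choose an element $x$ that is not $(n-1)$-small, and put $F=\langle x\rangle$. Then $S\simeq TF$. There is a least $m$ with $F\in\mathcal S_m$, and $m\ge n$.

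By Theorem 7.1, the nonzero object $F$ of $\mathcal F/\mathcal S_{m-1}$ is isomorphic to some $\omega_m(X)$. By Lemma 6.4, $\omega_m(X)$ has no nonzero subfunctor in $\mathcal S_{m-1}$. The isomorphism is therefore represented by a nonzero morphism $F'\to\omega_m(X)$ with $F'\subset F$.

Lemma 8.1 now gives a nonzero morphism $F'\to\omega_n(Z)$ with $Z$ locally finite. Its image $G$ lies in $\mathcal S_n$ by Proposition 6.3, and not in $\mathcal S_{n-1}$ by Lemma 6.4. Thus $TG$ is a nonzero subquotient of $S$, and $S\simeq TG\in\mathcal S_n/\mathcal S_{n-1}$. ∎

*Proof of Corollary 3.* Let $f:V\to U$ and $y\in F(U)$, and put $z=[f]\otimes y$. By Proposition 6.3 for $\mathcal F_{\mathcal Gr,0}=\mathcal F$, some power $\mathfrak p_0^d$ kills $y$. If $a=[g]\prod_{i=1}^d([g_i]-1)$ with $g_if=0$ for all $i$, then $\hat z(a)=[gf]\otimes\hat y(a)=0$. So $\mathfrak p_{f(V)}^d$ kills $z$, and $P_V\otimes F\in\mathcal S_n$.

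Define a nonzero object $X$ of $\mathcal F_{\mathcal Gr,n}$ by $X(U,B)=F(U)$. Send $[f]\otimes y$ to $y\in X(U,f(V))$ if $f$ is injective, and to zero otherwise. This is an epimorphism $P_V\otimes F\to\omega_n(X)$. By Lemma 6.4, $P_V\otimes F\notin\mathcal S_{n-1}$. Theorem 2 completes the proof. ∎

*Remark 8.2.* Every finitely generated object of $\mathcal F$ is noetherian ([PS17], [SS17]). This theorem was not used above. Together with Corollary 3, it shows that $P_{E_n}\otimes F$ is noetherian of type $n$, in the sense of [Dja06b], for every $n$ and every finite $F$.

## References

[Dja06a] A. Djament, *Catégories de foncteurs en grassmanniennes*, arXiv:math/0610598, 2006.

[Dja06b] A. Djament, *Catégories de foncteurs en grassmanniennes et filtration de Krull*, arXiv:math/0611861, 2006.

[Dja07] A. Djament, *Foncteurs en grassmanniennes, filtration de Krull et cohomologie des foncteurs*, Mém. Soc. Math. Fr. **111** (2007).

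[Dja09] A. Djament, *Le foncteur $V\mapsto\mathbb F_2[V]^{\otimes3}$ entre $\mathbb F_2$-espaces vectoriels est noethérien*, Ann. Inst. Fourier **59** (2009), 459–490.

[DT24] A. Djament and A. Touzé, *Sur la structure des représentations génériques des groupes linéaires infinis*, arXiv:2412.15231, 2024.

[Gab62] P. Gabriel, *Des catégories abéliennes*, Bull. Soc. Math. France **90** (1962), 323–448.

[Gan26] K. Ganapathy, *Axiomatics for generic categories in positive characteristic*, arXiv:2609.00302, 2026.

[Kuh94] N. J. Kuhn, *Generic representations of the finite general linear groups and the Steenrod algebra. I*, Amer. J. Math. **116** (1994), 327–360.

[Pas79] I. B. S. Passi, *Group rings and their augmentation ideals*, Lecture Notes in Math. **715**, Springer, 1979.

[Pow98a] G. M. L. Powell, *The Artinian conjecture for $I^{\otimes2}$*, with an appendix by L. Schwartz, J. Pure Appl. Algebra **128** (1998), 291–310.

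[Pow98b] G. M. L. Powell, *Polynomial filtrations and Lannes' $T$-functor*, $K$-Theory **13** (1998), 279–304.

[Pow98c] G. M. L. Powell, *The structure of indecomposable injectives in generic representation theory*, Trans. Amer. Math. Soc. **350** (1998), 4167–4193.

[Pow00] G. M. L. Powell, *The structure of the tensor product of $\mathbb F_2[-]$ with a finite functor between $\mathbb F_2$-vector spaces*, Ann. Inst. Fourier **50** (2000), 781–805.

[Pow01] G. M. L. Powell, *The tensor product theorem for $\tilde\nabla$-nilpotence and the dimension of unstable modules*, Math. Proc. Cambridge Philos. Soc. **130** (2001), 427–439.

[PS17] A. Putman and S. V Sam, *Representation stability and finite linear groups*, Duke Math. J. **166** (2017), 2521–2598.

[SS17] S. V Sam and A. Snowden, *Gröbner methods for representations of combinatorial categories*, J. Amer. Math. Soc. **30** (2017), 159–203.

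[SS19] S. V Sam and A. Snowden, *GL-equivariant modules over polynomial rings in infinitely many variables. II*, Forum Math. Sigma **7** (2019), e5.
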